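\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{lemdef}[thm]{Lemma-Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
{\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A_f}
\newcommand{\HH}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cores}{cor}
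\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Elliptic polylogarithms and Jannsen's conjecture]{Elliptic polylogarithms and Jannsen's conjecture for modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of weight $k\geq2$, let $\ell$ be a prime, and let $V_f$ be the $\ell$-adic Galois representation of $f$. We show that $H^2(\Z[1/S],V_f(n))=0$ for every $n\geq k+1$, as conjectured by Jannsen. In particular this holds for every elliptic curve over $\Q$, every $\ell$ and every $n\geq 3$. The proof rests on a vanishing theorem for triple products of values of the elliptic polylogarithm at torsion points.
\end{abstract}
\maketitle

{\small\setcounter{tocdepth}{2}\tableofcontents}

\section{Introduction}

The functions $\tilde\Gamma$ studied in \cite{EZ} are iterated integrals of the coefficients of the Kronecker function. Those of length one are, up to elementary transformations, the periods of the elliptic polylogarithm \cite{BL}, a local system on a punctured elliptic curve. The linear relations between the functions $\tilde\Gamma$ are determined in \cite{EZ}. The values at torsion points are a harder matter. The complex values of the elliptic polylogarithm compute special values of $L$-functions (\cite{Be}, \cite{Ki1}), and this shows that they do not vanish. The $\ell$-adic values are Galois cohomology classes, and their non-vanishing is tied to the following conjecture.

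Let $X$ be a smooth projective variety over a number field $F$, and let $S$ be a finite set of primes containing the primes above $\ell$ and those of bad reduction. Jannsen conjectured (\cite{Ja}, Conj.~1) that
$$
H^2\big(\mathcal O_F[1/S],H^i(X_{\bar F},\Q_\ell(n))\big)=0\qquad\text{for } n>i+1 .
$$
The analogue over function fields follows from the Weil conjectures. Over number fields, the case $i=0$ is a theorem of Soul\'e \cite{So}, which relies on Borel's computation of $K$-groups. No such computation is available for $i>0$. The conjecture amounts to the Bloch--Kato conjecture \cite{BK} on the dimension of the Selmer groups at these twists, and it appears as a hypothesis in work on the Tamagawa number conjecture (\cite{Ki1}, \cite{Ge}).

In this article we treat the representation $V_f$ of a newform $f$ of weight $k\geq2$, for which $i=k-1$. The main result (Thm.~\ref{thm:main}) is that
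$$
H^2(\Z[1/S],V_f(n))=0\qquad\text{for every prime $\ell$ and every } n\geq k+1 .
$$
There is no hypothesis on the level of $f$, on its behaviour at $\ell$, or on the image of $V_f$. The proof has three steps.

\begin{itemize}
\item[(a)] The values of the elliptic polylogarithm at torsion points are the Eisenstein classes on modular curves. We show that their triple cup products have no cuspidal component (Thm.~\ref{thm:triple}). The reason is that these products form a modular symbol for $\GL_3$, whose Hecke eigenvalues do not occur in the relevant degree of the cohomology of $\GL_3$.
\item[(b)] The product of a cyclotomic unit and an Eisenstein class is, in general, a sum of products of two Eisenstein classes (Prop.~\ref{prop:unit}). Together with (a), this shows that cup products of cyclotomic units with Kato's zeta elements vanish in $H^2(\Z[1/S],V_f(n))$ (Prop.~\ref{prop:product}).
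\item[(c)] We apply Kolyvagin's derivative to this identity. Global duality and the Chebotarev theorem then force the whole group to vanish (\S\ref{sect:proof}).
\end{itemize}

It follows that Jannsen's conjecture holds for $H^1$ of every elliptic curve over $\Q$, over every abelian number field (Cor.~\ref{cor:elliptic}). For elliptic curves with complex multiplication, we obtain the non-vanishing of the $\ell$-adic values of the elliptic polylogarithm considered in \cite{Ki1}, in all weights except the first (Cor.~\ref{cor:CM}).

\subsection{History and outlook}

For fixed $f$ and $\ell$, Kato's theorem (\cite{Ka}, Thm.~12.4) gives the vanishing for all $n$ outside a finite set, but does not determine this set. For elliptic curves with complex multiplication, Soul\'e and Wingberg proved the conjecture at regular primes; see \cite{Ki1}, \S1.1.4 and \cite{Ba}.

The principle that products of cyclotomic or Siegel units form modular symbols is due to Goncharov \cite{Go}, Brunault \cite{Br}, Busuioc and Sharifi. That these symbols are Eisenstein is at the heart of Sharifi's conjectures, whose higher-rank versions were proposed in \cite{FKS}. Sharifi and Venkatesh \cite{SV} derived the relations from residues on the square of an elliptic curve, and symbols for $\GL_n$ built from Siegel units are constructed in \cite{BPPS}. Our \S\ref{sect:symbol} is a variant of these constructions, with coefficients in the logarithm sheaf. Residues of products of Eisenstein classes were computed in \cite{HK1} and \cite{Ki2}. What appears to be new is the vanishing theorem (a), and its use to bound Galois cohomology.

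A product of three Eisenstein classes only reaches the twists $n\geq k+1$. We prove nothing at $n=k$, nor on the second part of Jannsen's conjecture, which concerns the range $2n<i+1$ and is of Leopoldt type.

\subsection{Organisation of the article}

In \S\ref{sect:eis} we recall the $\ell$-adic elliptic polylogarithm and the Eisenstein classes. The results on their cup products are proved in \S\ref{sect:products}. We prove the main result in \S\ref{sect:main} and derive its consequences in \S\ref{sect:appl}.

\subsection{Conventions, notation}

We fix a prime $\ell$ and an isomorphism $\bar\Q_\ell\simeq\mathbb C$. If $S$ is a finite set of primes containing $\ell$, then $G_S$ is the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$. The Kummer class of a unit $a$ is denoted $[a]$.

The representation $V_f$ is normalised so that a geometric Frobenius at a good prime $p$ has trace $a_p(f)$. It is absolutely irreducible. Dirichlet characters are viewed as Galois characters in such a way that $V_{f\otimes\chi}=V_f\otimes\chi$.

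For $p$ prime, let $T_{p,i}$ be the Hecke operator of $\GL_a$ given by summing over the sublattices with quotient $(\Z/p)^i$. The \emph{Hecke polynomial} is
$$
P^{(a)}_p(t):=\sum_{i=0}^a(-1)^ip^{i(i-1)/2}\,T_{p,i}\,t^i .
$$
On a spherical representation it acts as the inverse of the local $L$-factor, up to a fixed rescaling of $t$.

\section{The elliptic polylogarithm and the Eisenstein classes (based on \cite{BL}, \cite{Ki2})}\label{sect:eis}

We define the Eisenstein classes in \S\ref{sect:pol}, describe the action of Hecke operators on them in \S\ref{sect:adelic}, and compute their behaviour at the cusps in \S\ref{sect:cusps}.

\subsection{The logarithm sheaf and the polylogarithm}\label{sect:pol}

Let $Y$ be a smooth scheme of finite type over $\Z[1/\ell]$. Let $\pi:A\to Y$ be an abelian scheme of relative dimension $d$, with rational Tate module $\cH_A$. The logarithm sheaf $\Log_A$ is a projective system of lisse $\Q_\ell$-sheaves on $A$ with the following properties (\cite{BL}, \S1 and \cite{HK2}).

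\begin{itemize}
\item[(L1)] It is a module over $\pi^*\Sym\cH_A$, and it is compatible with products and base change. An isogeny $\beta:A\to A'$ induces an isomorphism $\Log_A\simeq\beta^*\Log_{A'}$.
\item[(L2)] For a torsion section $x$ one has $x^*\Log_A=\prod_{j\geq0}\Sym^j\cH_A$, compatibly with isogenies.
\item[(L3)] The system $R^i\pi_*\Log_A$ is zero for $i\neq2d$, and is $\Q_\ell(-d)$ for $i=2d$.
\end{itemize}

Cohomology with coefficients in $\Log_A$ means the inverse limit over the system. Its terms are finite-dimensional, so exact sequences are preserved. We always invert on $Y$ the degrees of the isogenies and the orders of the torsion sections that we use.

Let $\cE\to Y$ be an elliptic curve and $\cH:=\cH_{\cE}$. By (L3), there is a unique class
$$
\pol\in\Ext^1_{\cE\smallsetminus0}(\pi^*\cH,\Log_{\cE}(1))
$$
whose residue at $0$ is the inclusion $\cH\subset\prod_j\Sym^j\cH$. This is the \emph{elliptic polylogarithm}. We write it as a linear function $h\mapsto\pol(h)$ of $h\in\cH$.

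\begin{lemdef}\label{lem:eis}
(a) For a nowhere vanishing torsion section $x$, there are unique classes $\Eis^j(x)\in H^1(Y,\Sym^j\cH(1))$, $j\geq 0$, such that $x^*\pol(h)=h\cdot\Eis(x)$, where $\Eis:=\sum_j\Eis^j$. They are the \emph{Eisenstein classes}.

(b) For an isogeny $\beta$ one has $\sum_{\beta(y)=x}\beta\Eis(y)=\Eis(x)$.
\end{lemdef}

\begin{proof}
Comparing residues gives $h\pol(h')=h'\pol(h)$ and $\beta_*\pol(h)=\pol(\beta h)$. For $j\geq-1$, the Koszul sequence
$$
0\to\Sym^j\cH\to\Hom(\cH,\Sym^{j+1}\cH)\to\Hom(\wedge^2\cH,\Sym^{j+2}\cH)\to0
$$
is split exact. So the first identity implies (a), and then the second implies (b).
\end{proof}

Up to non-zero rational factors, these are the classes of \cite{Ki2}. Let $x$ be an $N$-torsion section, let $c>1$ be prime to $6\ell N$, and let ${}_c\vartheta$ be Kato's theta function. It is proved in {\it loc.\ cit.} that $c^2\Eis^j(x)-c^{-j}\Eis^j(cx)$ is a non-zero rational multiple of
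\begin{equation}\label{eq:moment}
\varprojlim_r\ \sum_{\ell^ry=x}[{}_c\vartheta(y)]\otimes(N\ell^ry)^{\otimes j},
\end{equation}
where the $r$-th term is taken with coefficients modulo $\ell^r$ and the sum is a trace.

\subsection{Schwartz functions and Hecke operators}\label{sect:adelic}

From now on, $\cE$ is the universal elliptic curve over the modular curves $Y(N)$. An algebraic representation $\cV$ of $\GL_2$ defines, through $\cH$, a sheaf on them. Set
$$
\HH^i(\cV(m)):=\varinjlim_N H^i\big(Y(N)_{\Z[1/N\ell]},\cV(m)\big)\otimes\bar\Q_\ell .
$$
This is a smooth representation of $G:=\GL_2(\A)$.

Let $\mathcal S$ be the space of locally constant, compactly supported functions $\A^2\to\bar\Q_\ell$ which vanish at $0$. By Lem.-Def.~\ref{lem:eis}(b), there is a $G$-equivariant map $\Eis^j:\mathcal S\to\HH^1(\Sym^j\cH(1))$ which sends the characteristic function of $x+\hat\Z^2$ to $\Eis^j(x)$ and satisfies
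\begin{equation}\label{eq:homog}
\Eis^j(\phi(a\,\cdot))=a^{-j}\Eis^j(\phi)\qquad(a\in\Q^\times).
\end{equation}

\begin{defn}
A vector in a representation of $G$ \emph{has character} $\epsilon$ if the central subgroup $\hat\Z^\times$ acts on it by $\epsilon$. It is \emph{ramified} if it has a character, and this character is non-trivial.
\end{defn}

\begin{lem}\label{lem:hecke}
Let $\phi_0$ be the characteristic function of $\Z_p^{a+1}\otimes\Z_p^a$. Then
$$P_p^{(a+1)}(t)\,\phi_0=(1-t)\,P_p^{(a)}(pt)\,\phi_0,$$
where the Hecke operators act on the first and second factor respectively.
\end{lem}

\begin{proof}
Both sides are supported on the lattice. Evaluate them at a matrix of rank $r$ modulo $p$. The value of $T_{p,i}\phi_0$ is the Gaussian binomial coefficient $\binom{a+1-r}{i}_p$ on the left, and $\binom{a-r}{i}_p$ on the right. By the $p$-binomial theorem, both sides equal $\prod_{i=0}^{a-r}(1-p^it)$.
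\end{proof}

Take $a=1$ and use \eqref{eq:homog}. If $\phi\in\mathcal S$ has a character, then for almost all $p$ the polynomial $P^{(2)}_p(t)$ acts on $\Eis^j(\phi)$ by
\begin{equation}\label{eq:eispoly}
(1-t)(1-\zeta p^{j+1}t),\qquad\zeta\text{ a root of unity}.
\end{equation}

For $k\geq2$ and $s\geq0$, set $\cV_{k,s}:=\Sym^{k-2}\cH\otimes(\det\cH)^s$. By the theorems of Manin--Drinfeld and Deligne, $\varinjlim_NH^1(Y(N)_{\bar\Q},\cV_{k,s}(3))\otimes\bar\Q_\ell$ is the direct sum of an Eisenstein part, whose Galois constituents are characters, and of the spaces $\pi_f\otimes V_f(k+s+1)$. Here $f$ runs over the newforms of weight $k$, and $\pi_f$ is the finite part of a cuspidal automorphic representation of weight $k$. If $p$ does not divide the level of $f$, then the central character of $\pi_f$ is unramified at $p$. Since $Y(N)$ is affine, the Hochschild--Serre spectral sequence gives $G$-equivariant maps
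$$
\HH^3(\cV_{k,s}(3))\longrightarrow\pi_f\otimes\varinjlim_SH^2(G_S,V_f(k+s+1)).
$$
The image of a class is called its \emph{$f$-component}.

\subsection{Residues at the cusps}\label{sect:cusps}

Let $\omega:(\Z/N)^2\to\Z/N$ be surjective. It defines a cusp of $Y(N)$, at which $\cE$ is the Tate curve over $F_N:=\Q(\mu_N)((\mathsf q^{1/N}))$, and $x$ is $\mathsf q^{\omega(x)/N}$ times a root of unity. We identify $\Q(\mu_N)$ with the field of constants of $Y(N)$.

Over $F_N$ there is a canonical quotient $\Sym^j\cH\to\Q_\ell$. Write the image of $\Eis^j(x)$ in $H^1(F_N,\Q_\ell(1))$ as
$$
r_\omega(x)[\mathsf q]+e_\omega(x),\qquad r_\omega(x)\in\Q_\ell,\quad e_\omega(x)\in H^1(\Q(\mu_N),\Q_\ell(1)),
$$
and extend $r$ and $e$ linearly to functions $\phi$. A class $\xi\in H^2(Y(N),\Sym^j\cH(2))$ has in the same way an image in $H^2(F_N,\Q_\ell(2))$. We denote its residue by $\Res_\omega\xi\in H^1(\Q(\mu_N),\Q_\ell(1))$. The map $\Res=(\Res_\omega)_\omega$ commutes with the Hecke operators, and
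\begin{equation}\label{eq:res}
\Res_\omega\big(\Eis^0(\phi)\cup\Eis^j(\phi')\big)=r_\omega(\phi)e_\omega(\phi')-r_\omega(\phi')e_\omega(\phi).
\end{equation}

\begin{lem}\label{lem:cusps}
(a) If $j>0$ or $\omega(x)\neq0$, then $e_\omega(x)=0$. Otherwise $e_\omega(x)=\pm[1-\zeta_x]$, where $\zeta_x$ is the root of unity corresponding to $x$ and the sign is universal.

(b) Every ramified function of $\omega$ of parity $(-1)^j$ is of the form $r(\phi)$, for some $\phi$ with the same character.

(c) The kernel of $\Res$ is killed by every element of the Hecke algebra away from $N\ell$ which kills the parabolic cohomology of $Y(N)_{\bar\Q}$.
\end{lem}

\begin{proof}
(a) Let $y$ be a torsion point of the Tate curve. By the product expansion, ${}_c\vartheta(y)$ is the product of a power of $\mathsf q$, a root of unity, a principal unit and, only when $y$ is a root of unity, a cyclotomic number. Principal units are $\ell$-divisible. If $y$ is a root of unity and $j>0$, then $(N\ell^ry)^{\otimes j}$ maps to zero in the quotient $\Z/\ell^r$. So \eqref{eq:moment} gives the case $j>0$. For $j=0$, it shows that $\Eis^0(x)$ is the class of a Siegel unit, and we read off its leading coefficient.

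(b) The number $r_\omega(x)$ is a fixed non-zero multiple of the Bernoulli value $B_{j+2}(\{\omega(x)/N\})$ (\cite{Ki2}, \S1.1). So (b) is the surjectivity of the horospherical map (\cite{Be}, \S3; see also \cite{HK1}).

(c) The group $H^2(G_S,H^0(Y(N)_{\bar\Q},\Sym^j\cH(2)))$ is zero. This is clear for $j>0$, and is \cite{So} for $j=0$. So $H^2(Y(N)_{\Z[1/S]},\Sym^j\cH(2))$ is $H^1$ of $G_S$ with coefficients in the geometric $H^1$. The geometric $H^1$ modulo its parabolic part is a direct summand of the cohomology of the cusps. Hence the kernel of $\Res$ is the image of $H^1(G_S,H^1_{\rm par})$.
\end{proof}

\section{Cup products of Eisenstein classes}\label{sect:products}

After a lemma on arrangements (\S\ref{sect:arr}), we show that triple products of Eisenstein classes form a modular symbol (\S\ref{sect:symbol}), and deduce that their $f$-components vanish (\S\ref{sect:triple}). Products with cyclotomic units are treated in \S\ref{sect:units}.

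\subsection{The logarithm sheaf on the complement of an arrangement}\label{sect:arr}

Let $A\to Y$ be an abelian scheme of relative dimension $d$. Let $U\subset A$ be the complement of finitely many torsion translates of abelian subschemes of codimension one. Assume that all components of their intersections are also translates of abelian subschemes by torsion sections; this holds after a finite \'etale base change. A \emph{flag} is a chain of such components of dimensions $d-1,\dots,0$.

\begin{lem}\label{lem:arr}
Let $\mathcal F$ be a lisse sheaf on $Y$. Then $H^i(U,\Log_A\otimes\mathcal F)=0$ for $i<d$. A class in $H^d(U,\Log_A\otimes\mathcal F)$ is zero if its iterated residues along all flags are zero.
\end{lem}

\begin{proof}
We use induction on $d$ and on the number of divisors. The case $d=0$ is trivial, and the case $U=A$ follows from (L3).

Let $B$ be one of the divisors, let $U'$ be the complement of the others, and set $B^\circ:=B\cap U'$. By (L1), (L2) and Poincar\'e reducibility, the restriction of $\Log_A$ to $B$ is a product of sheaves of the form $\Log_B\otimes\mathcal F'$. So the lemma holds for $B^\circ$. Omitting the coefficients, we have the Gysin sequence
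$$
H^{i-2}(B^\circ)(-1)\to H^i(U')\to H^i(U)\to H^{i-1}(B^\circ)(-1).
$$
It gives the first statement, and it shows that enlarging an arrangement induces an injection on $H^d$.

Suppose that all iterated residues of $\xi\in H^d(U)$ vanish. By induction, its residue along $B$ vanishes, so $\xi$ extends to $U'$. The residues of the extension along the other divisors vanish, by the injectivity in dimension $d-1$. So the extension is zero.
\end{proof}

\subsection{A modular symbol for $\GL_3$}\label{sect:symbol}

Set $\Lambda:=\Z^3$. Lines and planes are subspaces of $\Lambda_\Q$. We work in the free abelian group on the pairs $(H\supset L)$ of a plane and a line. For planes $H\neq H'$, set
$$d(H,H'):=(H\supset H\cap H')-(H'\supset H\cap H'),$$
and set $d(H,H):=0$. The \emph{apartment} of three planes is
$$
[H_1,H_2,H_3]:=d(H_1,H_2)+d(H_2,H_3)+d(H_3,H_1).
$$
It is zero unless $H_1\cap H_2\cap H_3=0$.

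\begin{defn}
Let $H_1\cap H_2\cap H_3=0$. Choose $\beta\in\GL_3(\Q)$ which takes the coordinate plane $\{z_i=0\}$ to $H_i$ for each $i$. Let $\phi$ be a Schwartz function on $\A^2\otimes\Lambda$ which vanishes on each $\A^2\otimes H_i$. Write $\phi\circ\beta=\sum\phi_1\otimes\phi_2\otimes\phi_3$ with $\phi_i\in\mathcal S$, and set
$$
\Phi(H_1,H_2,H_3)(\phi):=\sum\beta\big(\Eis(\phi_1)\cup\Eis(\phi_2)\cup\Eis(\phi_3)\big).
$$
This is an element of $\prod_m\HH^3(\Sym^m(\cH\otimes\Lambda)(3))$.
\end{defn}

By \eqref{eq:homog}, this does not depend on $\beta$. The map $\phi\mapsto\Phi(H_1,H_2,H_3)(\phi)$ is $G$-equivariant, and for $\gamma\in\GL_3(\Q)$ one has
\begin{equation}\label{eq:equiv}
\Phi(\gamma H_1,\gamma H_2,\gamma H_3)(\gamma\phi)=\gamma\,\Phi(H_1,H_2,H_3)(\phi).
\end{equation}

\begin{prop}\label{prop:manin}
Let $\sum_\alpha n_\alpha[H^\alpha_1,H^\alpha_2,H^\alpha_3]=0$ be a relation between non-zero apartments. Let $X\in(\Q/\Z)^2\otimes\Lambda$ be such that $v(X)\neq0$ for the primitive equation $v$ of each plane $H^\alpha_i$. Let $\phi$ be the characteristic function of $X+\hat\Z^2\otimes\Lambda$. Then
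$$\sum_\alpha n_\alpha\Phi(H^\alpha_1,H^\alpha_2,H^\alpha_3)(\phi)=0.$$
\end{prop}

\begin{proof}
Work over a modular curve $Y$ of sufficiently divisible level. Set $A:=\cE\otimes\Lambda$. Let $U\subset A$ be the complement of the abelian subschemes $\cE\otimes(H^\alpha_i\cap\Lambda)$. Then $X$ is a section of $U$.

Let $\mathcal L$ be the set of lines $H_i^\alpha\cap H_j^\alpha$, and choose a generator $w_L$ of $L\cap\Lambda$ for each $L\in\mathcal L$. Define
$$
\Pi:\cH^{\otimes\mathcal L}\to\Sym(\cH\otimes\Lambda),\qquad\otimes_Lh_L\mapsto\prod_L(h_L\otimes w_L).
$$
For each $\alpha$, take for $\beta_\alpha$ the matrix whose columns are the three relevant vectors $w_L$. It defines an isogeny $\cE^3\to A$, and $\beta_\alpha^{-1}(U)\subset(\cE\smallsetminus0)^3$. Push $\pol\boxtimes\pol\boxtimes\pol$ forward by $\beta_\alpha$, and multiply by $h_L\otimes w_L$ for all the other lines $L\in\mathcal L$. This gives a class
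$$
\theta_\alpha\in\Ext^3_U(\cH^{\otimes\mathcal L},\Log_A(3)).
$$

The only non-zero iterated residues of $\pol\boxtimes\pol\boxtimes\pol$ are those along the six coordinate flags. They are equal to $h_1h_2h_3$ times the signature of the flag, up to a universal sign. Residues commute with finite \'etale push-forward. So the iterated residue of $\theta_\alpha$ along the flag through the origin attached to $(H\supset L)$ is $\Pi$ times the coefficient of $(H\supset L)$ in the $\alpha$-th apartment, up to the same sign. Its other iterated residues vanish. By Lem.~\ref{lem:arr}, we get $\sum n_\alpha\theta_\alpha=0$.

The pull-back by $X$ of a push-forward by $\beta_\alpha$ is a sum over the preimages of $X$. So Lem.-Def.~\ref{lem:eis}(a) gives $X^*\theta_\alpha=\Pi\cdot\Phi(H^\alpha_1,H^\alpha_2,H^\alpha_3)(\phi)$. Finally, multiplication by $\Pi$ is an injective map of $\GL_2$-representations
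$$\Sym^m(\cH\otimes\Lambda)\to\Hom\big(\cH^{\otimes\mathcal L},\Sym^{m+|\mathcal L|}(\cH\otimes\Lambda)\big).$$
It is therefore split, and so it is injective on cohomology.
\end{proof}

\subsection{The vanishing of triple products}\label{sect:triple}

\begin{thm}\label{thm:triple}
Let $\phi_1,\phi_2,\phi_3\in\mathcal S$ be ramified, and let
$$\mathrm{pr}:\Sym^{j_1}\cH\otimes\Sym^{j_2}\cH\otimes\Sym^{j_3}\cH\to\cV_{k,s}$$
be a map of $\GL_2$-representations. For every newform $f$ of weight $k$, the $f$-component of
$\mathrm{pr}\big(\Eis^{j_1}(\phi_1)\cup\Eis^{j_2}(\phi_2)\cup\Eis^{j_3}(\phi_3)\big)$ is zero.
\end{thm}

\begin{proof}
Let $W$ be the representation of $\GL_3$ of highest weight $(k-2+s,s,0)$. By Cauchy's formula, the $\cV_{k,s}$-isotypic part of $\Sym(\cH\otimes\Lambda)$ is $\cV_{k,s}\otimes W$, and $\mathrm{pr}$ is induced by a linear form on $W$. Project $\Phi$ to this part, take the $f$-component, and apply an arbitrary linear form to the latter. This gives a function with values in $W$, which we still denote by $\Phi$. Set $\phi:=\phi_1\otimes\phi_2\otimes\phi_3$. We have to show that $\Phi(Z_0)(\phi)=0$, where $Z_0$ is the apartment of the coordinate planes.

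\emph{Step 1: an invariant symbol.} By \eqref{eq:homog}, we may assume that the $\phi_i$ are functions on $(N^{-1}\Z/\Z)^2$, for some multiple $N\geq3$ of $\ell$. Write $\phi=\phi_N\otimes\phi^N$, where $\phi^N$ is the characteristic function of the standard lattice away from $N$. Let $\Sigma$ be the group of matrices in $\GL_3(\Q)$ which are integral and invertible at the primes dividing $N$, and diagonal modulo $N$. Set $\Gamma:=\Sigma\cap\GL_3(\Z)$. For $\gamma\in\Sigma$ one has $\gamma\phi_N=\epsilon(\gamma)\phi_N$, where $\epsilon(\gamma)=\prod_i\epsilon_i(\gamma_{ii})$ and the Dirichlet characters $\epsilon_i$ are non-trivial. Let $W_\epsilon$ be the $\Sigma$-module $W\otimes\epsilon^{-1}$.

Let $\cT$ be the incidence graph of the lines and planes which are congruent modulo $N$ to a coordinate line or plane. The group $\Sigma$ acts on $\cT$. Since $\SL_a(\Z)\to\SL_a(\Z/N)$ is onto, $\Gamma$ acts transitively on the vertices, and on the edges, in a given class modulo $N$. The graph is connected. Indeed, each of its lines lies in one of its planes, and a plane congruent to $\{z_i=0\}$ meets $\{z_j=0\}$, for $j\neq i$, in a line of $\cT$.

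A cycle of $\cT$ passing successively through planes $H^{(i)}$ is equal to $\sum_i[H,H^{(i)},H^{(i+1)}]$, for any plane $H$ of $\cT$. Every point $X$ in the support of $\phi$ has three non-zero coordinates, so $v(X)\neq0$ for the primitive equation $v$ of any plane of $\cT$. By Prop.~\ref{prop:manin}, the rule $Z\mapsto\Phi(Z)(\phi)$ therefore defines a linear map
$$\Psi:H_1(\cT,\Z)\to W_\epsilon .$$
By \eqref{eq:equiv}, for $\gamma\in\Sigma$ we have
\begin{equation}\label{eq:action}
(\gamma\Psi)(Z)=\Phi(Z)(\phi_N\otimes\gamma\phi^N).
\end{equation}
In particular $\Psi$ is $\Gamma$-invariant. Since $Z_0\in H_1(\cT,\Z)$, it suffices to show that $\Psi=0$.

\emph{Step 2: its Hecke eigenvalues.} The Hecke algebra of $(\Sigma,\Gamma)$ is the spherical Hecke algebra of $\GL_3$ away from $N$. Let $P_{f,p}(t)$ be the polynomial by which $P_p^{(2)}(t)$ acts on the spherical vectors of $\pi_f$. We combine \eqref{eq:action}, Lem.~\ref{lem:hecke} with $a=2$, and the $G$-equivariance of $\Phi$. This gives, for almost all $p$,
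\begin{equation}\label{eq:eigen}
P^{(3)}_p(t)\,\Psi=(1-t)\,P_{f,p}(pt)\,\Psi .
\end{equation}
This is the eigensystem of an isobaric sum of two terms. One is a power of the norm character, and the other is a twist of a cusp form of weight $k$. By \cite{JS}, Thm.~4.4, the terms of an isobaric sum are determined by almost all of its Hecke polynomials.

\emph{Step 3: this eigensystem does not occur.} Let $C_1,C_0$ be the chain groups of $\cT$. The exact sequence $0\to H_1(\cT,\Z)\to C_1\to C_0\to\Z\to0$ shows that, if $\Psi\neq0$, then the eigensystem \eqref{eq:eigen} occurs in one of the finite-dimensional spaces
$$
H^0(\Gamma,\Hom(C_1,W_\epsilon)),\qquad H^1(\Gamma,\Hom(C_0,W_\epsilon)),\qquad H^2(\Gamma,W_\epsilon).
$$
We use the standard description of the cohomology of a parabolic subgroup $P$, with Levi factor $M$ and nilradical $\mathfrak u$ (\cite{HR}, Ch.~4). The space $H^i(\Gamma\cap P,W_\epsilon)$ is built from the spaces $H^{i-j}(\Gamma_M,H^j(\mathfrak u,W_\epsilon))$, where $\Gamma_M$ is the image of $\Gamma\cap P$ in $M$, and its eigensystems are parabolically induced from those of the latter.

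By Shapiro's lemma, the first space is a sum of cohomology groups of Borel subgroups. Its eigensystems are sums of three characters, so they differ from \eqref{eq:eigen}.

The second space is the sum of the $H^1(\Gamma\cap P,W_\epsilon)$, where $P$ is the stabiliser of a coordinate line or plane. Here $M=\GL_1\times\GL_2$, and $\GL_1$ acts on one coordinate, say the $i$-th. The element $p\in\GL_1(\Q)$ acts on $H^j(\mathfrak u,W_\epsilon)$ by $\epsilon_i(p)^{-1}$ times a power of $p$. So every eigensystem has a term equal to $\epsilon_i^{\pm1}$ times a power of the norm. As $\epsilon_i\neq1$, it differs from \eqref{eq:eigen}.

An eigensystem of the third space occurs either in the interior cohomology, or in $H^2$ of the Borel--Serre boundary. In the first case it belongs to the discrete spectrum (\cite{HR}, Ch.~3). Since $3$ is prime, it is then cuspidal or one-dimensional \cite{MW}, and so differs from \eqref{eq:eigen}. In the second case, the Mayer--Vietoris sequence shows that it comes from a Borel subgroup, or from $H^2$ of a maximal parabolic subgroup. Cusp forms on $\GL_2$ contribute only to $H^1(\Gamma_M,-)$, so only the spaces $H^1(\Gamma_M,H^1(\mathfrak u,W_\epsilon))$ remain. By Kostant's theorem, for both types of maximal parabolic subgroup, $H^1(\mathfrak u,W)$ is a twist of the representation $\Sym^{k+s-1}$ of $\GL_2$. The cusp forms which occur thus have weight $k+s+1\neq k$. This is again incompatible with \eqref{eq:eigen}, and so $\Psi=0$.
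\end{proof}

\subsection{Products with cyclotomic units}\label{sect:units}

Let $\chi\neq1$ be an even Dirichlet character modulo $M$, not necessarily primitive. Set
$$
u_\chi:=\sum_{b\in(\Z/M)^\times}\chi(b)\,[1-\zeta_M^b]\in\HH^1(\Q_\ell(1)),
$$
where $\zeta_M$ is the Weil pairing of the universal basis of $\cE[M]$. The group $G$ acts on $u_\chi$ by a character of finite order, namely $\chi^{\pm1}$ composed with the determinant.

\begin{prop}\label{prop:unit}
Let $\phi\in\mathcal S$ have a character, and set $\eta:=\Eis^j(\phi)$. Assume that the character of $u_\chi\cup\eta$ is none of $\chi^{\pm1},\chi^{\pm2}$. Then $u_\chi\cup\eta$ is a linear combination of classes $\Eis^0(\phi_1)\cup\Eis^j(\phi_2)$ with $\phi_1,\phi_2$ ramified.
\end{prop}

\begin{proof}
We may assume $u_\chi\neq0$. Work at a sufficiently divisible level $N$. For each cyclic subgroup $C\subset(\Z/N)^2$ of order $M$, choose a generator $x_C$, and let $\phi_C$ be the function $bx_C\mapsto\chi(b)$, extended by zero. It has a character $\epsilon_1\in\{\chi^{\pm1}\}$. By Lem.~\ref{lem:cusps}(a), one has $e_\omega(\phi_C)=c_C(\omega)u_\chi$, where $c_C(\omega)$ is a root of unity if $\omega(C)=0$, and is zero otherwise. Each $\omega$ kills exactly one subgroup $C$.

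Let $\epsilon$ be the character of $u_\chi\cup\eta$. Consider the function of $\omega$ equal to $r_\omega(\phi)/c_C(\omega)$ if $\omega(C)=0$, and to zero otherwise. It has parity $(-1)^j$ and character $\epsilon_2:=\epsilon/\epsilon_1$. By assumption, $\epsilon_2\neq1$ and $\epsilon_2\neq\epsilon_1$. By Lem.~\ref{lem:cusps}(b), this function is $r(\phi_C')$ for some $\phi'_C$ of character $\epsilon_2$. Set
$$
\xi:=\sum_C\Eis^0(\phi_C)\cup\Eis^j(\phi_C').
$$
One has $\Res(u_\chi\cup\eta)=-r(\phi)u_\chi$, so \eqref{eq:res} gives
\begin{equation}\label{eq:diff}
\Res(\xi-u_\chi\cup\eta)=\sum_Cr(\phi_C)\,e(\phi'_C).
\end{equation}

By \eqref{eq:eispoly}, the class $u_\chi\cup\eta$ is a Hecke eigenvector. Its Hecke polynomial is
\begin{equation}\label{eq:twistpoly}
(1-\chi(p)^{\pm1}t)(1-\zeta p^{j+1}t),\qquad\zeta\text{ a root of unity}.
\end{equation}
The two roots have different absolute values. By Deligne's bound, this eigensystem does not occur in parabolic cohomology.

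It does not occur in the right-hand side of \eqref{eq:diff} either. For $j>0$, this side is zero by Lem.~\ref{lem:cusps}(a). For $j=0$, the same lemma shows that it takes values in an eigenspace of $\Gal(\Q(\mu_N)/\Q)$, and this is not the eigenspace of $u_\chi$ because $\epsilon_2\neq\epsilon_1$. The Hecke polynomials on the space of functions of $\omega$ have the form \eqref{eq:eispoly}. So those on residues with values in this eigenspace have the form \eqref{eq:twistpoly}, with $\chi$ replaced by a different character.

Hence there are Hecke operators $t_1,t_2$ which fix $u_\chi\cup\eta$, such that $t_1$ kills \eqref{eq:diff} and $t_2$ kills the parabolic cohomology. By Lem.~\ref{lem:cusps}(c), we get $u_\chi\cup\eta=t_2t_1\xi$. The result follows, since the set of ramified functions is stable under $G$.
\end{proof}

\section{The vanishing of $H^2$}\label{sect:main}

In this section, $f$ is a newform of weight $k\geq2$ and level $N_f$, and $n\geq k+1$. We set $V:=V_f(n)$. The coefficient field is a sufficiently large finite extension $K$ of $\Q_\ell$, with ring of integers $\mathcal O$. We introduce two Euler systems in \S\ref{sect:euler} and show in \S\ref{sect:cup} that their cup products vanish. The main result is deduced in \S\S\ref{sect:lift} and \ref{sect:proof}.

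\subsection{Two Euler systems}\label{sect:euler}

\begin{lem}\label{lem:local}
For every prime $v$ one has $H^0(\Q_v,V)=H^2(\Q_v,V)=0$. The group $H^2(G_S,V)$ does not depend on the finite set $S$ containing the primes dividing $\ell N_f$.
\end{lem}

\begin{proof}
For $v\neq\ell$, the Frobenius eigenvalues on $V_f$ have weight at most $k$, by the theorems of Deligne and Carayol. So those on $V$ and on $V(-1)$ have negative weight. The Hodge--Tate weights of $V$ and of $V(-1)$ are non-zero. The first statement now follows from local duality, and the second from the Gysin sequence.
\end{proof}

Fix an odd prime $p_0\nmid\ell N_f$. Let $\rho$ be a Dirichlet character of conductor a power of $p_0$, with $\rho^2\neq1$. Let $\theta\neq1$ be a character of conductor $\ell^a$. Set $\chi:=\rho\theta$, and let $M$ be its conductor. Let $N'$ be the level of $f':=f\otimes\rho$, and let $S$ be the set of primes dividing $\ell p_0N_f$.

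Choose integers $c,d>1$ which are prime to $6\ell N'$ and congruent to $1$ modulo $N'$. We use Kato's zeta elements (\cite{Ka}, (8.1.3) and Ex.~13.3)
$$
z_m:={}_{c,d}z_m^{(\ell)}\big(f',\,k+1-n,\,k-1,\,1,\,\mathrm{prime}(m\ell N')\big),
$$
where the fourth argument is the identity of $\SL_2(\Z)$. They are classes over $\Z[\mu_m,1/\ell]$, with values in a fixed lattice of $V_{f'}(n-1)$. Write this lattice as $T(-1)\otimes\rho$ with $T\subset V$, and set
$$
T_1:=T(-1)\otimes\chi,\qquad T_2:=\mathcal O(1)\otimes\chi^{-1},\qquad V_i:=T_i\otimes_{\mathcal O} K .
$$
Thus $T_1\otimes T_2=T$.

\begin{defn}
Let $q$ be $1$, or a prime not in $S$ and not dividing $cd$. We define
$$z(q)\in H^1(\Q(\mu_q),T_1),\qquad u(q)\in H^1(\Q(\mu_q),T_2)$$
as the corestrictions of $z_{q\ell^a}\otimes\theta$ and of $[1-\zeta_M\zeta_q]\otimes\chi^{-1}$. We set $z:=z(1)$ and $u:=u(1)$.
\end{defn}

These classes are unramified outside $S$ and $q$. If $q\equiv1$ modulo $\ell^mN'M$, then Kato's norm relation (\cite{Ka}, Prop.~8.12) gives
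\begin{equation}\label{eq:norm}
\cores z(q)=P_q\,z,\qquad P_q\equiv2-a_q(f)\pmod{\ell^m}.
\end{equation}

\begin{lem}\label{lem:choice}
One can choose $\rho$ and $\theta$ so that $\chi$ is even, $\chi$ is non-trivial on the decomposition group of each $v\in S$, and $z$ is not torsion.
\end{lem}

\begin{proof}
The system $(z_{\ell^a})_a$ is an element of the Iwasawa cohomology of $V_{f'}$, which is free of rank one after inverting $\ell$ (\cite{Ka}, Thm.~12.4). We specialise it at the twist $V_{f'}(1)$ and at a character $\theta'$ of $\ell$-power conductor. By \cite{Ka}, Thms.~6.6 and 9.7, the dual exponential of this specialisation is the product of three factors. The first depends on $c$ and $d$, and is non-zero for almost all $\theta'$. The second is the value at $k-1$ of an imprimitive $L$-function of the dual of $f'$, twisted by $\theta'$. It is non-zero for almost all $\theta'$ (\cite{Ka}, Thm.~13.5).

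The third factor is the part of the modular symbol $\delta(f',k-1,1)$ whose sign under complex conjugation is prescribed by $\theta'(-1)$. This symbol is supported on the path from $0$ to $i\infty$. So it is an eigenvector of complex conjugation, with a sign depending only on $k$. It is non-zero if $L(f',k-1)$ and $L(f',1)$ are non-zero. By the same Thm.~13.5, this holds for all but finitely many $\rho$.

For such $\rho$, the system is thus non-zero on a component of the Iwasawa algebra. It follows that $z$ is not torsion for infinitely many $\theta$ of a certain parity, and this parity depends only on $k$ and $n$. Take $\rho$ of the same parity, so that $\chi$ is even. The condition at $S$ holds as soon as $\theta$ has large order.
\end{proof}

We fix such a choice. By Dirichlet's unit theorem and the non-vanishing of $L(1,\chi)$, the space $H^1(G_S,V_2)$ is then one-dimensional and spanned by $u$. Moreover $H^2(\Q_v,V_2)=0$ for $v\in S$.

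\subsection{The cup products of the two systems}\label{sect:cup}

\begin{prop}\label{prop:product}
For every $q$ as above and every $\sigma\in\Gal(\Q(\mu_q)/\Q)$, the class $\cores(\sigma u(q)\cup z(q))\in H^2(G_{S\cup\{q\}},T)$ is torsion.
\end{prop}

\begin{proof}
Extend scalars to $\bar\Q_\ell$. For a character $\psi$ modulo $q$, let $z_\psi\in H^1(\Q,V_1\otimes\psi)$ and $u_\psi\in H^1(\Q,V_2\otimes\psi^{-1})$ be the components of $z(q)$ and $u(q)$. It suffices to show that $u_\psi\cup z_\psi=0$. By Lem.~\ref{lem:local}, we may enlarge the set of ramified primes to check this. If $\psi$ is odd then $u_\psi=0$, so we assume that $\psi$ is even.

We first recall the construction of $z_m$ for $m=q\ell^a$ (\cite{Ka}, \S\S8.4 and 8.9). Let $L$ be a multiple of $qMN'$ with the same prime factors, and let $(x_1,x_2)$ be the universal basis of $\cE[L]$. Set $s:=n-k-1$. Kato takes the product of the units ${}_c\vartheta$ and ${}_d\vartheta$ at the universal basis of level $L\ell^r$, twists it, and takes the trace to $Y(L)$. As $\ell$ divides $L$, this trace is a sum over all pairs of $\ell^r$-th division points of $x_1$ and $x_2$. So it is the cup product of two classes \eqref{eq:moment}, of degrees $n-3$ and $s$, projected to $\cV_{k,s}$. One then takes the trace to $Y_1(N')\otimes\Q(\mu_m)$, where $Y_1(N')$ is defined by a multiple of $x_2$, and projects to $f'$.

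It follows that $z_\psi$ is the image of a class
$$
\xi=\mathrm{pr}(\eta_1\cup\eta_2)\in\HH^2(\cV_{k,s}(2))
$$
under the map induced by a Galois-equivariant map $\varphi:H^1(Y(L)_{\bar\Q},\cV_{k,s}(2))\to V_1\otimes\psi$. Here $\eta_i$ is a combination of Eisenstein classes at non-zero multiples of $x_i$.

The matrix $\diag(b,1)$, for $b\in(\Z/L)^\times$, multiplies $x_1$ by $b$ and fixes $x_2$. It acts trivially on $Y_1(N')$, and through $b$ on $\Q(\mu_m)$. So $\varphi$ transforms under it by $(\theta\psi)(b)^{\pm1}$. Averaging over $b$, we may assume that $\eta_1=\Eis^{n-3}(\phi_3)$, where $\phi_3$ has character $(\theta\psi)^{\pm1}$. This character is non-trivial, and it is unramified at $p_0$.

Let $\mathbf e\in H^0(Y(L)_{\bar\Q},\bar\Q_\ell)$ be an invertible function on which the Galois group acts by $\chi\psi$. Then $\tilde u:=u_\psi\otimes\mathbf e\in\HH^1(\Q_\ell(1))$ is a multiple of the class $u_{\chi'}$ of \S\ref{sect:units}, where $\chi'=(\chi\psi)^{\pm1}$ is taken modulo $qM$. The class $u_\psi\cup z_\psi$ is the image of $\tilde u\cup\xi$ under the map induced by
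$$\varphi\circ\mathbf e^{-1}:H^1(Y(L)_{\bar\Q},\cV_{k,s}(3))\to V .$$
This map is Galois-equivariant, so it factors through the summand $\pi_f\otimes V$. It remains to show that the $f$-component of $\tilde u\cup\xi$ is zero.

Decompose $\eta_2$ according to characters. The central character of $\pi_f$ and the character of $\phi_3$ are unramified at $p_0$. So a term $\eta$ of $\eta_2$ can contribute only if the character of $\tilde u\cup\eta$ is unramified at $p_0$. Since $\rho^2\neq1$, this character is then none of $\chi'^{\pm1},\chi'^{\pm2}$. By Prop.~\ref{prop:unit}, the class $\tilde u\cup\eta$ is a combination of products of two Eisenstein classes of ramified functions. As $\phi_3$ is ramified too, Thm.~\ref{thm:triple} applies.
\end{proof}

\subsection{Lifting a class of the dual Selmer group}\label{sect:lift}

The class $z\in H^1(G_S,\Hom(T_2,T))$ defines an extension of $G_S$-modules
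$$
0\to T\to U\to T_2\to0,
$$
whose connecting maps are, up to sign, cup product with $z$. Its dual is an extension
$$
0\to\mathcal O\otimes\chi\to U^*(1)\to T^*(1)\to0 .
$$
Let $\mathbf v$ be a basis of the first term.

\begin{lem}\label{lem:lift}
If $H^2(G_S,V)\neq0$, then there is a class $\tilde y\in H^1(G_S,U^*(1))$ which is locally trivial at $S$ and at $\infty$, and whose image $y\in H^1(G_S,V^*(1))$ is non-zero.
\end{lem}

\begin{proof}
The space $H^1(G_S,V_2)$ is spanned by $u$, and $u\cup z$ is torsion by Prop.~\ref{prop:product} with $q=1$. So $H^2(G_S,V)\to H^2(G_S,U\otimes K)$ is injective. The local $H^2$ of $V$ and of $U\otimes K$ vanish at all $v\in S$. By Poitou--Tate duality, the transpose of this injection is the map between the subspaces of locally trivial classes in $H^1(G_S,U^*(1)\otimes K)$ and in $H^1(G_S,V^*(1))$. This map is therefore onto, and its target is non-zero. Lift a non-zero element, and multiply the lift by a large power of $\ell$.
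\end{proof}

Fix cocycles representing $\tilde y$, $z$ and $u$. Set $F_\infty:=\Q(\mu_{N'M\ell^\infty})$. Let $g\in G_{F_\infty}$ be such that $\det(g-1\mid V)\neq0$. The coinvariants of $g$ on $U^*(1)\otimes K$ then have basis $\mathbf v$. We write the image of $\tilde y(g)$ in these coinvariants as $\nu(g)\mathbf v$. The cocycle $u$ restricts to a homomorphism $G_{F_\infty}\to\mathcal O$.

\begin{lem}\label{lem:g}
There exists $g\in G_{F_\infty}$ such that $\det(g-1\mid V)$, $u(g)$ and $\nu(g)$ are all non-zero.
\end{lem}

\begin{proof}
Let $\Omega$ be the extension of $F_\infty$ cut out by $V$. The $\ell$-adic Lie group $\Gal(\Omega/\Q)$ has a faithful semisimple representation, so its Lie algebra is reductive. The modules $V^*(1)$, $V_1$ and $V_2$ are semisimple of non-zero weight, so this Lie algebra has no invariants in them. By Lazard's comparison with Lie algebra cohomology, their $H^1$ over $\Gal(\Omega/\Q)$ vanishes. Hence $y$, $z$ and $u$ restrict to non-zero equivariant homomorphisms on $G_\Omega$.

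The determinant of $V$ is trivial on $G_{F_\infty}$. Suppose that every element of this group had the eigenvalue $1$. The group would then act unipotently, hence trivially, since it is normal in $G_\Q$ and $V$ is irreducible. Then $V$ would be abelian, which is false. So $\det(g-1\mid V)\neq0$ for some $g\in G_{F_\infty}$. Multiplying $g$ by an element of $G_\Omega$, we can arrange that $u(g)\neq0$.

The irreducible modules $V^*(1)$ and $V_1$ have different weights. So the image of $(y,z):G_\Omega\to V^*(1)\oplus V_1$ spans the target. These two modules are in duality over $\Omega$. Hence there exist $h_1,h_2\in G_\Omega$ with
$$
\lambda:=\langle z(h_1),y(h_2)\rangle-\langle z(h_2),y(h_1)\rangle\neq0 .
$$
The commutator $h:=[h_1,h_2]$ acts trivially on $U^*(1)$, and satisfies $u(h)=0$ and $\tilde y(h)=\pm\lambda\mathbf v$. So $\nu(gh)=\nu(g)\pm\lambda$, and one of $g$ and $gh$ has the required properties.
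\end{proof}

\subsection{Proof of the main result}\label{sect:proof}

\begin{thm}\label{thm:main}
Let $f$ be a newform of weight $k\geq2$, let $\ell$ be a prime, and let $S$ be a finite set of primes containing $\ell$ and the primes dividing the level of $f$. Then $H^2(G_S,V_f(n))=0$ for every integer $n\geq k+1$.
\end{thm}

\begin{proof}
By Lem.~\ref{lem:local}, we may take $S$ as in \S\ref{sect:euler}. Assume that $H^2(G_S,V)\neq0$. Fix $\tilde y$ as in Lem.~\ref{lem:lift} and $g$ as in Lem.~\ref{lem:g}. Set $\Delta:=\det(g-1\mid V)$.

Let $m$ be a large integer. By the Chebotarev theorem, there is a prime $q\notin S$, $q\nmid cd$, with a Frobenius element $\mathrm{Fr}_q$ having the following properties. It acts as $g$ on $U/\ell^m$ and on $\mu_{N'M\ell^{m+1}}$, and the cocycles $\tilde y$ and $u$ take the same values on $\mathrm{Fr}_q$ and on $g$ modulo $\ell^m$. In particular $q\equiv1$ modulo $N'M\ell^{m+1}$, and $P_q\equiv\Delta$ modulo $\ell^m$ in \eqref{eq:norm}. Set $S':=S\cup\{q\}$.

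\emph{Step 1: the derivative class.} Let $F_q$ be the maximal real subfield of $\Q(\mu_q)$ of $\ell$-power degree. Let $\sigma$ be an element of the inertia group at $q$ which generates $\Gal(F_q/\Q)$, and set $D:=\sum_{i=0}^{[F_q:\Q]-1}i\sigma^i$. Denote by $u_q,z_q$ the corestrictions of $u(q),z(q)$ to $F_q$. Kolyvagin's construction for the Euler system of cyclotomic units gives a class $\kappa\in H^1(G_{S'},T_2/\ell^m)$ such that
\begin{equation}\label{eq:kappa}
\kappa|_{F_q}\equiv Du_q,\qquad\kappa(\sigma)\equiv(\text{unit})\cdot u(g)\pmod{\ell^m}
\end{equation}
(\cite{Ru}, \S3.2, Lem.~4.4.13 and Thms.~4.5.1, 4.5.4).

\emph{Step 2: its product with $z$ has bounded order.} By the projection formula, \eqref{eq:norm} and \eqref{eq:kappa}, the class $\Delta\,\kappa\cup z$ is the reduction modulo $\ell^m$ of
$$\cores(Du_q\cup z_q)\in H^2(G_{S'},T).$$
By Prop.~\ref{prop:product}, this element is torsion. Consider the Gysin sequence
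$$
0=H^0(\mathbb F_q,T(-1))\to H^2(G_S,T)\to H^2(G_{S'},T)\to H^1(\mathbb F_q,T(-1)).
$$
The last term is killed by $\det(\mathrm{Fr}_q-1\mid T(-1))$, which has the same valuation as $\Delta$ since $m$ is large. The torsion subgroup of $H^2(G_S,T)$ is finite. So the torsion subgroup of $H^2(G_{S'},T)$ has exponent bounded independently of $m$ and $q$.

There is thus an integer $e$, independent of $m$ and $q$, such that $\ell^e\kappa\cup z=0$. This means that $\ell^e\kappa$ lifts to a class $\tilde\kappa\in H^1(G_{S'},U/\ell^m)$.

\emph{Step 3: reciprocity.} The sum of the local pairings of $\tilde\kappa$ and $\tilde y$ is zero. Since $\tilde y$ is locally trivial at $S$ and $\infty$, the pairing at $q$ is zero. As $\tilde y$ is unramified at $q$, this says that
$$
\langle\tilde\kappa(\sigma),\tilde y(g)\rangle\equiv0\pmod{\ell^m}.
$$
The vector $\tilde\kappa(\sigma)\in U/\ell^m$ is fixed by $g$, and its image in $T_2/\ell^m$ is $\ell^e\kappa(\sigma)$. By the definition of $\nu(g)$, there is an integer $e'$, depending only on $g$, such that $\ell^{e'}\nu(g)\in\mathcal O$ and
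$$\ell^{e'}\tilde y(g)\in\ell^{e'}\nu(g)\mathbf v+(g-1)U^*(1).$$
Using \eqref{eq:kappa}, we obtain
$$
\ell^{e+e'}\nu(g)\,u(g)\equiv0\pmod{\ell^m}.
$$
The left-hand side is non-zero and does not depend on $m$. For large $m$, this is a contradiction.
\end{proof}

\section{Selmer groups and values of the elliptic polylogarithm}\label{sect:appl}

We translate Thm.~\ref{thm:main} into a statement on Bloch--Kato Selmer groups in \S\ref{sect:selmer}, and specialise it to elliptic curves in \S\ref{sect:ell}.

\subsection{The Bloch--Kato conjecture on dimensions}\label{sect:selmer}

Denote by $\mathrm{Sel}(V)$ the Bloch--Kato Selmer group of a representation $V$ of $G_\Q$. It is conjectured in \cite{BK} that, when $V^{G_\Q}=0$, the dimension of $\mathrm{Sel}(V)$ is the order of vanishing of $L(V^*(1),s)$ at $s=0$.

\begin{cor}
Let $f$ be a newform of weight $k\geq2$ and let $\ell$ be a prime. Then $\mathrm{Sel}(V_f(n))$ has dimension $1$ for $n\geq k+1$, and is zero for $n\leq-1$. So the Bloch--Kato conjecture on dimensions holds at all these twists.
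\end{cor}

\begin{proof}
Let $n\geq k+1$ and $V:=V_f(n)$. Since $V$ is odd, Thm.~\ref{thm:main} and the global Euler characteristic formula give $\dim H^1(G_S,V)=1$. By Lem.~\ref{lem:local}, the group $H^1(\Q_v,V)$ is zero for $v\neq\ell$, and has dimension $2$ for $v=\ell$. The Bloch--Kato subspace at $\ell$ also has dimension $2$, because $\mathrm{Fil}^0D_{\rm dR}(V)=0$. So $\mathrm{Sel}(V)=H^1(G_S,V)$.

The dual local conditions are zero. Hence $\mathrm{Sel}(V^*(1))$ is dual to $H^2(G_S,V)=0$. Now $V^*(1)=V_{\bar f}(k-n)$, where $\bar f$ is the conjugate newform, and this gives the case of negative twists. Finally, $L(f,n)\neq0$, and by the functional equation $L(\bar f,s)$ has a simple zero at $s=k-n$.
\end{proof}

\subsection{Elliptic curves}\label{sect:ell}

\begin{cor}\label{cor:elliptic}
Let $A$ be an elliptic curve over $\Q$, or more generally a quotient of a Jacobian $J_1(N)$. Let $F$ be an abelian number field. Let $S$ be a finite set of primes containing $\ell$, the primes of bad reduction of $A$, and the primes ramified in $F$. Then
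$$H^2\big(\mathcal O_F[1/S],H^1(A_{\bar\Q},\Z_\ell(n))\big)$$
is finite for every $n\geq3$.
\end{cor}

\begin{proof}
The group is finitely generated over $\Z_\ell$. By the modularity theorem and Shapiro's lemma, its tensor product with $\bar\Q_\ell$ is a sum of groups $H^2(G_S,V_{f\otimes\chi}(n))$, with $f$ of weight $2$ and $\chi$ a Dirichlet character. These vanish by Thm.~\ref{thm:main}.
\end{proof}

Let now $E$ be an elliptic curve over an imaginary quadratic field $F$, with complex multiplication by $\mathcal O_F$. Let $\psi$ be its Hecke character and $\mathfrak f$ the conductor of $\psi$. For $n\geq2$, Deninger constructed an $\mathcal O_F$-submodule $\mathcal R_\psi\subset H^2_{\mathcal M}(E,\Q(n))$ of rank one, whose complex regulator gives the leading coefficient of $L(\bar\psi,s)$ at $s=2-n$. Its $\ell$-adic regulator is obtained from the values of the $\ell$-adic elliptic polylogarithm at $\mathfrak f$-torsion points (\cite{Ki1}, \S1.2).

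\begin{cor}\label{cor:CM}
Let $n\geq3$, let $\ell\nmid6\,\mathrm N\mathfrak f$, and let $S$ be the set of primes dividing $\ell\mathfrak f$. Set $H^i_\ell:=H^i(\mathcal O_F[1/S],T_\ell E(n-1))$. Then $H^2_\ell$ is finite, and the $\ell$-adic regulator is injective on $\mathcal R_\psi$. The $\mathcal O_F\otimes\Z_\ell$-module generated by its image has index $\#H^2_\ell$ in $H^1_\ell$, as predicted by the Tamagawa number conjecture.
\end{cor}

\begin{proof}
After extension of scalars, the representation induced from $H^1(E_{\bar F},\Q_\ell)$ to $G_\Q$ is $V_f\oplus V_{\bar f}$, where $f$ is the newform of weight $2$ attached to $\psi$. So $H^2_\ell$ is finite by Thm.~\ref{thm:main}. The other statements are proved in \cite{Ki1}, Thm.~1.1.5, under the assumption that $H^2_\ell$ is finite.
\end{proof}

\end{document}
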